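\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\eps{\varepsilon}
\def\Z{\mathbb{Z}}
\def\E{\mathbf{E}}
\def\Pr{\mathbf{P}}
\def\cC{\mathcal{C}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\rad{\mathrm{rad}}
\def\cp{\mathrm{cap}}

\title{Contraction and dissipation of waves in the 2D Abelian sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how a wave of topplings in the stationary Abelian sandpile on the square lattice
differs from the wave that follows it. We show that in a box of radius $n$, where an
avalanche has of order $n^2$ topplings on average, the expected total area lost from one
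wave to the next lies between $n^2(\log n)^{-C}$ and $Cn^2/\log n$. The contraction
exponent of Priezzhev, Ktitarev and Ivashkevich (1996) is therefore $1$, and not the
predicted $3/4$. Nevertheless the relative change between large consecutive waves tends to
$0$. The proof rests on an exact law for waves that reach the boundary. In any simply
connected region, if the source is at distance $d$ from the boundary, the expected number of
such waves is $(1+o(1))\pi/(3\log d)$, and the number of particles that one of them
dissipates is asymptotically exponential with mean $(3/\pi)\log d$. The constant comes from
the expansion of a $3\times3$ determinant in terms of the conformal radius, and does not
depend on the shape or roughness of the region.
\end{abstract}

\tableofcontents

\section{Introduction}

An avalanche of the Abelian sandpile \cite{BTW,Dhar} can be split into waves \cite{IKP}.
A single wave is a component of a uniform two-component spanning forest, and much is known
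about it \cite{BHJ}. Far less is known about how a wave is related to its successor. The
physics predictions for the planar avalanche exponents rest on this relation
\cite{PKI}, and its form has been disputed since they were made \cite{PB,KP}.

In this paper we determine, up to logarithmic factors, how much area is lost between
consecutive waves. Along the way we find the exact asymptotic frequency of the waves that
dissipate at the boundary, and the limit law of the amount they dissipate.

\subsection{Background and main results}

Let $D\subset\Z^2$ be a finite set containing the origin $o$. A sandpile
$\eta:D\to\{0,1,\dots\}$ is \textbf{stable} if $\eta\le3$. A vertex with at least $4$
particles may \textbf{topple}, passing one particle to each neighbour, and particles
leaving $D$ are lost. Adding particles at random and stabilising defines a Markov chain,
whose stationary law is uniform on its \textbf{recurrent} states \cite{Dhar}.

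Add a particle at $o$ to a stationary sandpile. If $o$ is unstable, topple it once and then
stabilise all other vertices. No vertex topples twice in doing so, and the toppled set is the
first \textbf{wave} $W_1$. Repeating this while $o$ is unstable gives $W_2,W_3,\dots$.
After the last wave we put $W_k=\emptyset$. In the box $\Lambda_n=[-n,n]^2\cap\Z^2$,
Dhar's formula \cite{Dhar} shows that the expected number of waves is of order $\log n$,
and that $\E\sum_k|W_k|$ is of order $n^2$.

Priezzhev, Ktitarev and Ivashkevich \cite{PKI} treated consecutive waves as nested. They
predicted that a wave of size $s$ loses on average $s^\alpha$ vertices, with
$\alpha=3/4$, and deduced their avalanche exponents from this. Paczuski and Boettcher
\cite{PB} found in simulations that the next wave is often larger, and proposed instead a
non-degenerate scaling form for the ratio $|W_{k+1}|/|W_k|$; see also \cite{KP}. Since
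waves need not be nested, we measure the contraction by $W_k\setminus W_{k+1}$. For
$D=\Lambda_n$, let
\[ \kappa_n(z)=\E\,\#\{k:z\in W_k\setminus W_{k+1}\}. \]
Here and below $|z|$ is the maximum norm. Considering only the last wave gives
$\kappa_n(z)\ge|z|^{-3/4+o(1)}$ for large boxes \cite{BHJ}. The closest earlier work is
Bou-Rabee's recent proof that planar avalanches are finite \cite{BR}. Its main estimate
bounds transitions of this kind by $C(\log|z|)^{-c}$, for an unspecified $c>0$.

\begin{theorem}\label{thm:contr}
There is a constant $C<\infty$ such that the following hold.\\
(i) As $|z|\to\infty$, uniformly in $n\ge2|z|$,
\[ (\log|z|)^{-C}\le\kappa_n(z)\le\frac{\pi/3+o(1)}{\log|z|}. \]
The upper bound is uniform in $n\ge|z|$.\\
(ii) For $D=\Lambda_n$ and all large $n$,
\[ \frac{n^2}{(\log n)^{C}}\le\E\sum_k|W_k\setminus W_{k+1}|\le\frac{Cn^2}{\log n}. \]
\end{theorem}

Our second result allows general regions.

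\begin{assumption}\label{a:D}
The set $D\subset\Z^2$ is finite, and both $D$ and $D^c=\Z^2\setminus D$ are connected.
\end{assumption}

Write $d(v)=\min\{|v-x|:x\in D^c\}$. For $A\subset D$, let $L(A)$ be the number of edges
from $A$ to $D^c$. Thus $L(W_k)$ particles are lost during the $k$-th wave.

\begin{theorem}\label{thm:diss}
Fix $t\ge0$. As $d=d(o)\to\infty$, uniformly over $D$ satisfying Assumption \ref{a:D},
\[ \E\,\#\Big\{k:L(W_k)>\frac{3t}{\pi}\log d\Big\}=(1+o(1))\,\frac{\pi e^{-t}}{3\log d}. \]
\end{theorem}

\begin{remark}\ \\
(a) If the mean contraction of waves of size $s$ were at most $Cs^\alpha$ for all $s$ and
$n$, the sum in Theorem \ref{thm:contr}(ii) would be $O(n^{2\alpha}\log n)$. So this is
false for every $\alpha<1$.\\
(b) The total area gained between waves is at most the total area lost. Hence
$\E\sum_k|W_k\triangle W_{k+1}|\le(C/\log n)\,\E\sum_k|W_k|$. For a wave sampled in
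proportion to its size, $|W_{k+1}|/|W_k|$ therefore tends to $1$ in probability, and the
scaling form of \cite{PB} degenerates in the limit.\\
(c) The case $t=0$ of Theorem \ref{thm:diss} gives the frequency of the dissipating waves
studied in \cite{HILP}. By planar duality it concerns a spanning tree branch touching a
free boundary. It can be read as a sharp boundary analogue of Schramm's theorem that trunk
and dual trunk are disjoint in the scaling limit \cite{Sch}. The independence of the shape
is in the spirit of Makarov's theorem \cite{Mak}.\\
(d) We do not determine the correct power of the logarithm in Theorem \ref{thm:contr}, and
our results do not identify the exponents of complete avalanches.
\end{remark}

\emph{Outline of the paper.}
Section \ref{sec:prelim} collects facts on forests, burning and random walk. In Section
\ref{sec:tripod} we derive a Poisson equation for the number of boundary contacts of a
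tree. Its source term is a measure on tripods, whose mass we compute. In Section
\ref{sec:diss} we solve the equation asymptotically and prove Theorem \ref{thm:diss}.
Theorem \ref{thm:contr} is proved in Section \ref{sec:contr}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $D$ satisfies Assumption \ref{a:D}, $B(x,r)=\{y\in\Z^2:|y-x|\le r\}$, and
$a=3/\pi$. The positive constants $c,C$ may change from line to line and never depend
on $D$.

\subsection{Rooted forests}

Let $\Delta f(v)=\sum_{w\sim v}(f(v)-f(w))$. For finite $V\subset\Z^2$, let $\Delta_V$ be
the Dirichlet Laplacian, $G_V=\Delta_V^{-1}$ and $\tau(V)=\det\Delta_V$. Let $\partial V$
be the set of edges $e=(e^-,e^+)$ with $e^-\in V$ and $e^+\notin V$. We write $H_V(v,e)$
for the probability that simple random walk from $v$ leaves $V$ through $e$.

A \textbf{forest on $V$} assigns an outgoing edge to each vertex of $V$, without cycles.
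The vertices of $V^c$ are its \textbf{roots}, and there are $\tau(V)$ such forests. The
\textbf{branch} $\Gamma_v$ is the path from $v$ to a root, to which $v$ is said to be
\textbf{joined}. As a set, a branch consists of its vertices in $V$. In the uniform forest,
\begin{equation}\label{e:branch}
 \Pr[\Gamma_v=\gamma]=\tau(V\setminus\gamma)/\tau(V),
\end{equation}
and given $\Gamma_v=\gamma$ the rest is a uniform forest on $V\setminus\gamma$. The branch
is distributed as the loop-erasure of a random walk stopped on leaving $V$ \cite{Wil}.
Erasing the loops of the time-reversed walk gives the same law \cite[Section 7.2]{Law}.
We use this \emph{backward erasure} unless stated otherwise.

If $V'\subset V$, the uniform forests can be coupled so that every unoriented edge of the
forest on $V'$ lies in the forest on $V$ \cite[Theorem 10.4, Exercise 10.8]{LP}. As noted
in \cite[Lemma 2.2]{BR}, this has the following consequence.
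\begin{itemize}
\item[(M)] Colour the roots red and blue. The set of vertices joined to red roots increases
stochastically when red roots are added, and when blue roots are removed or recoloured.
\end{itemize}

In the uniform forest on $D$, let $\cT_v$ be the set of vertices whose branch has the same
last edge as $\Gamma_v$, and put $L_v=L(\cT_v)\ge1$. Let $\mu_{D,v}$ give mass $1/\tau(D)$
to each forest on $D\setminus\{v\}$. In such a forest, let $W$ consist of $v$ and the
vertices joined to $v$. Attaching $W$ to $D^c$ by one of its $L(W)$ boundary edges gives
every forest on $D$ exactly once, with $\cT_v=W$. This is the joining argument of
\cite{BR}, and it yields
\begin{equation}\label{e:join}
 \mu_{D,v}[L(W)>x]=\E\big[L_v^{-1}\mathbf 1_{L_v>x}\big],\qquad x\ge0.
\end{equation}

\subsection{Burning and waves}

Let $\zeta$ be stable on $V$. Send particles into $V$ one at a time along oriented edges,
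using each oriented edge at most once. A vertex $v$ \textbf{burns} when it has received
$4-\zeta(v)$ particles, and we record the edge that carried the last of these. An edge is
available if its tail is a root or has burnt. By Dhar's test \cite{Dhar}, $\zeta$ is
recurrent if and only if all of $V$ burns. There are $\tau(V)$ recurrent sandpiles.
The next lemma is a standard form of the burning bijection; compare \cite{MD,CLB,JW}.

\begin{lemma}\label{lem:burn}
Suppose the next available edge is chosen by a fixed rule that depends only on the edges
used so far and on which of them were recorded. Then the recorded edges define a bijection
from recurrent sandpiles on $V$ to forests on $V$.
\end{lemma}

\begin{proof}
The forest determines the course of the procedure, step by step, and this determines
$\zeta$. The two sets have the same size.
\end{proof}

We say that $v$ \textbf{burns from} a set $A$ of roots if it burns when no edges from other
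roots are used. A set is \textbf{held} if no edges from it are used. In either case the
final burnt set does not depend on the order.

Let $\cR'$ be the set of recurrent sandpiles on $D\setminus\{o\}$. Map a pair consisting of
a recurrent sandpile on $D$ and one of its waves to the configuration $\xi$ on
$D\setminus\{o\}$ just before that wave. This is a bijection onto $\cR'$ \cite{IKP,BHJ}.
The wave $W(\xi)$ consists of $o$ and the vertices that burn from $o$. Lemma
\ref{lem:burn}, with the burning from $o$ carried out first, gives
\begin{equation}\label{e:waves}
 \E\sum_{k:W_k\neq\emptyset}f(W_k)=\mu_{D,o}[f(W)].
\end{equation}

\subsection{Random walk near the boundary}

Let $\cC(A,A')$ denote effective conductance in $\Z^2$. For $A\subset D$, put
\[ \cp(A)=\cC(A,D^c)=\sum_{e\in\partial D}\Pr^{e^-}[\text{the walk visits $A$ before $D^c$}]. \]
This is monotone and subadditive. We often use that the conductance across an annulus of
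fixed aspect ratio is bounded.

Let $S$ be a walk from $v$, stopped on leaving $D$, and let $T_r=\min\{t:d(S_t)\le r\}$.
Put $Q(u)=B(u,\lfloor d(u)/10\rfloor)$. The \textbf{Whitney boxes of $S$} are
$Q(u_0),Q(u_1),\dots$, where $u_0=v$ and $u_{i+1}$ is the point at which $S$ next leaves
$Q(u_i)$.

\begin{lemma}\label{lem:rw}\ \\
(i) For $x\in D^c$ and $1\le r\le R$, the walk visits both $B(x,r)$ and $B(x,R)^c$ with
probability at most $C(r/R)^c$.\\
(ii) Both $r^{-2}\sum_{w:r\le d(w)\le2r}G_D(v,w)$ and $\E\,\#\{i:r\le d(u_i)\le2r\}$ are at
most $C\min\{1,(d(v)/r)^c\}$.\\
(iii) For $1\le r\le R$ we have $\E\,\cp(S[T_R,T_r])\le C\log(2R/r)$. Also
$\E L_v\le C\log(2d(v))$.
\end{lemma}

\begin{proof}
While crossing a dyadic annulus around $x$, the walk makes a circuit with probability at
least $c$. Such a circuit meets $D^c$, which gives (i). Likewise, from any $w$ with
$d(w)\le2r$ the walk leaves $D$ within $Cr^2$ steps with probability at least $c$. Together
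with (i), this bounds the Green function sum. The walk spends on average at least
$c\,d(u_i)^2$ steps in $Q(u_i)$, so the rest of (ii) follows. For (iii), sum (ii) over
dyadic scales, using $\cp(Q(u))\le C$ and $\E[L_v\,|\,\Gamma_v]=\cp(\Gamma_v)$.
\end{proof}

For a path $\gamma$ ending at $x\in D^c$, let $\sigma_\rho(\gamma)$ be its longest final
segment inside $B(x,\rho)$.

\begin{lemma}\label{lem:end}
Let $\Gamma$ be the backward erasure of $S$.\\
(i) If $\rho$ is a positive integer and $d(v)\ge2\rho$, then $\sigma_\rho(\Gamma)$ is
unchanged when $S$ is replaced by its part from time $T_{2\rho}$ on.\\
(ii) If the part of $S$ from time $T_r$ on has diameter at most $\rho$, then
$\Gamma\setminus\sigma_\rho(\Gamma)\subset S[0,T_r]$. For $1\le r\le\rho$, the hypothesis
fails with probability at most $C(r/\rho)^c$.
\end{lemma}

\begin{proof}
Before $T_{2\rho}$ the walk avoids $B(x,\rho+1)$, so this part of it erases nothing of the
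path from $x$ up to its first vertex outside $B(x,\rho)$. In (ii), that vertex and all
subsequent ones are visited by the reversed walk at or after its first exit from
$B(x,\rho)$. The probability bound is Lemma \ref{lem:rw}(i).
\end{proof}

\subsection{Localising boundary contacts}

For $A\subset U\cap D$, take a uniform forest on $(U\cap D)\setminus A$. Let $N(A,U)$ be
the number of $e\in\partial D$ such that $e^-$ lies in $A$ or is joined to $A$. Given
$\Gamma_v$, the variable $L_v$ has the law of $N(\Gamma_v,D)$. For a path $\gamma$ ending
at $x\in D^c$, we abbreviate
\[ N_\rho(\gamma)=N(\sigma_\rho(\gamma),B(x,2\rho))\ge1. \]

\begin{lemma}\label{lem:split}
Let $U_1,\dots,U_k$ be disjoint and non-adjacent, with $U_i\cap D\subset U$, and let
$A_i\subset A\cap U_i$. The forest defining $N(A,U)$ can be coupled with independent
variables $N(A_i,U_i)$ so that, for each $i$, at least $N(A_i,U_i)$ of the counted edges
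are joined to $A\cap U_i$. Moreover,
\[ \E\Big[N(A,U)-\sum_iN(A_i,U_i)\Big]
   \le\cp\Big(A\setminus\bigcup_iA_i\Big)+\sum_i\cC(A_i,U_i^c). \]
\end{lemma}

\begin{proof}
Make every vertex outside $\bigcup_iU_i$ a root. The new forest can be coupled inside the
old one, and its parts in the $U_i$ are independent. Their counts are $N(A\cap U_i,U_i)$,
which dominate $N(A_i,U_i)$ by (M).

Next, $\E N(A,U)\le\cp(A\setminus\bigcup_iA_i)+\sum_i\cp(A_i)$. The difference
$\cp(A_i)-\E N(A_i,U_i)$ is the weight of the walks from $\partial D$ to their first visit
to $A_i$ that meet $U_i^c$. Reversing these walks bounds it by $\cC(A_i,U_i^c)$.
\end{proof}

In particular, $N_\rho(\Gamma_v)$ is stochastically increasing in $\rho$ and is dominated
by $L_v$.

\section{The tripod measure}\label{sec:tripod}

\subsection{A Poisson equation}

Let $d(v)\ge2$. A \textbf{tripod} at $v$ is an ordered triple
$(\gamma_1,\gamma_2,\gamma_3)$ of disjoint paths in $D\setminus\{v\}$, each starting at a
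neighbour of $v$ and ending with an edge of $\partial D$. Write
$A=\{v\}\cup\gamma_1\cup\gamma_2\cup\gamma_3$. Let $\Theta_v$ give mass $1/\tau(D)$ to each
pair consisting of a tripod and a forest on $D\setminus A$, and let $t(v)$ be its total
mass. The tripod itself has weight $\tau(D\setminus A)/\tau(D)$, which is symmetric in the
three legs.

Let $L^{(i)}$ count the $e\in\partial D$ with $e^-$ in or joined to $\gamma_i$. Edges joined
to $v$ are counted in $L^{(3)}$. Put $\psi_\lambda(v)=\E e^{-\lambda L_v}$.

\begin{lemma}\label{lem:poisson}
We have
\[ \Delta\psi_\lambda(v)
   =-\lambda\int_0^1\Theta_v\big[e^{-\lambda L^{(1)}-s\lambda L^{(3)}}\big]\,ds. \]
\end{lemma}

\begin{proof}
Put $\phi(x)=e^{-\lambda x}$. A forest on $D$ is a forest on $D\setminus\{v\}$ together
with an edge from $v$ to a neighbour $w'\notin W$. For $w\notin W$, let $\ell_w$ be the
number of boundary edges of the tree of $w$ in the latter forest. Then
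\[ \Delta\psi_\lambda(v)
   =\mu_{D,v}\Big[\sum_{(w,w')}\big(\phi(L(W)+\ell_{w'})-\phi(\ell_w)\big)\Big], \]
where the sum is over ordered pairs of neighbours of $v$ outside $W$ with disjoint
branches. By symmetry we may replace $\ell_{w'}$ by $\ell_w$.

Terms with $L(W)=0$ now vanish. Share each other term equally among the $L(W)$ boundary
edges $e$ of $W$. The branches of $w$ and $w'$, and the path in $W$ from $v$ to $e$, form a
tripod. Each pair counted by $\Theta_v$ arises exactly once in this way, with
$L^{(1)}=\ell_w$ and $L^{(3)}=L(W)$. Hence
$\Delta\psi_\lambda(v)=\Theta_v[(\phi(L^{(1)}+L^{(3)})-\phi(L^{(1)}))/L^{(3)}]$, which is
the claim.
\end{proof}

\subsection{The mass of the tripod measure}

Let $\Omega$ be the union of the open squares of side $2$ centred at the points of $D$.
It is simply connected. Let $\rad(v)$ be its conformal radius seen from $v$, so that
$d(v)\le\rad(v)\le Cd(v)$ by Koebe's theorem.

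Triple points of spanning trees were first computed by determinants in \cite{Ken}. Our
computation is of the kind used by Elvidge and J\'arai \cite{EJ} for the height $0$
probability: we expand a local determinant and sum over lattice directions to obtain a
multiple of $\rad^{-2}$.

\begin{proposition}\label{prop:mass}
As $d(v)\to\infty$, uniformly in $D$, we have $t(v)=(8a+o(1))\,\rad(v)^{-2}$.
\end{proposition}

\begin{proof}
Write $d=d(v)$, $V=D\setminus\{v\}$ and $g=G_D(v,v)=\tau(V)/\tau(D)$. Since $g$ is an
effective resistance, $g\le d$.

Fix three neighbours $w_1,w_2,w_3$ of $v$, labelled so that $w_1$ and $w_3$ are opposite,
and distinct $e_1,e_2,e_3\in\partial D$. Fomin's identity \cite{Fom} states that, for the
uniform forest on $V$,
\[ \det\big(H_V(w_i,e_j)\big)=\sum_\pi\mathrm{sgn}(\pi)\,
   \Pr[\Gamma_{w_i}\text{ ends with }e_{\pi(i)}\text{ for }i=1,2,3]. \]
By planarity, the permutations that occur differ by cyclic shifts, and so have the same
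sign. Therefore
\begin{equation}\label{e:fomin}
 t(v)=6\sum_{\{w_1,w_2,w_3\}}\ \sum_{\{e_1,e_2,e_3\}}g\,\big|\det\big(H_V(w_i,e_j)\big)\big|.
\end{equation}

Put $p_e(w)=H_D(w,e)/H_D(v,e)$ and $\beta_w=g-G_D(w,v)$. The four numbers $\beta_w$,
$w\sim v$, are non-negative and sum to $1$. The Markov property gives
\[ H_V(w,e)=H_D(v,e)\,\big(p_e(w)-1+\beta_w/g\big). \]
Let $b_i$ be the row $(p_{e_j}(w_i)-1)_j$. The Harnack inequality and the difference
estimates \cite[Section 6.3]{LL} give $|b_i|\le C/d$ and $|b_1+b_3|\le C/d^2$. Expanding by
multilinearity, with $\mathbf 1=(1,1,1)$, we get
\[ g\det\big(H_V(w_i,e_j)\big)=\prod_jH_D(v,e_j)\,
   \big[(\beta_{w_1}+\beta_{w_3})\det(\mathbf 1,b_1,b_2)+O(d^{-3})\big]. \]

Let $f$ map $\Omega$ conformally onto the unit disc, with $f(v)=0$ and $f'(v)>0$. Let
$\zeta_e$ be the limit of $f$ along the edge $e$. By \cite[Proposition 2.2]{LSW}, as
$d\to\infty$,
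\[ p_e(w)=\frac{1-|f(w)|^2}{|f(w)-\zeta_e|^2}+o(1), \]
uniformly in $D$, $e$ and $w\in B(v,d/2)$. (In this display $|\cdot|$ is the complex
modulus.) Since second differences are $O(d^{-2})$, it follows that for $w\sim v$,
\[ p_e(w)-1=2\,\Re\big(\overline{\zeta_e}(w-v)\big)/\rad(v)+o(1/d). \]
Hence $|\det(\mathbf 1,b_1,b_2)|$ equals $8\,\rad(v)^{-2}$ times the area of the triangle
$\zeta_{e_1}\zeta_{e_2}\zeta_{e_3}$, up to $o(d^{-2})$.

As $\sum_eH_D(v,e)p_e(w)=1$, every weak limit of the law of $\zeta_e$ under $H_D(v,\cdot)$
has Poisson integral $1$ near the origin, and so is uniform. Three independent uniform
points on the unit circle span a triangle of mean area $3/(2\pi)$. Finally,
$\beta_{w_1}+\beta_{w_3}$ sums to $2$ over the four sets $\{w_1,w_2,w_3\}$. Thus
\eqref{e:fomin} gives $\rad(v)^2\,t(v)\to2\cdot8\cdot3/(2\pi)=8a$.
\end{proof}

\subsection{Decoupling the legs}

Fix $\theta>0$, and let $J$ be large. Until the end of Section \ref{ssec:gamma}, constants
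may depend on $\theta$. Define
\[ F_\lambda(v)=\big(1+a\lambda\log\rad(v)\big)^{-2},\qquad
   \eps(r)=\sup|\psi_\lambda(v)-F_\lambda(v)|, \]
where the supremum is over all $D$, all $v\in D$ with $d(v)\le r$, and all
$0\le\lambda\le\theta/J$.

We generate the third leg by a random walk. Give a pair of legs $(\gamma_1,\gamma_2)$ the
weight $\tau(D\setminus\gamma)/\tau(D)$, where $\gamma=\gamma_1\cup\{v\}\cup\gamma_2$. Sum
over the neighbours $w\notin\gamma$ of $v$, and run a walk $S$ from $w$ until it leaves
$D$. Let $\widetilde\Theta_v$ be the restriction of this measure to the event that $S$
leaves $B(v,d(v)/2)$ before hitting $\gamma$, and let $m(v)$ be its mass. Let $E$ be the
event that $S$ never hits $\gamma$. By \eqref{e:branch}, restricting further to $E$ and
erasing loops gives the tripod marginal of $\Theta_v$.

\begin{lemma}\label{lem:m}
If $40\le r\le d(u)/8$, then $\sum_{v:r/2<d(v)\le r}G_D(u,v)\,m(v)\le C$.
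\end{lemma}

\begin{proof}
We first show that $\sum_{v\in Q}m(v)\le C$ for each box $Q=Q(y)$ with $d(y)\ge10$. The
boundary-to-boundary paths $\gamma$ that meet $Q$ have total weight at most
$\sum_{e\in\partial D}\Pr[\Gamma_{e^-}\cap Q\ne\emptyset]\le\cp(Q)\le C$. For each such
$\gamma$, the sum of the escape probabilities over $v\in\gamma\cap Q$ and $w\sim v$ is at
most $\cC(Q,B(y,d(y)/4)^c)\le C$.

By the Harnack inequality, $G_D(u,v)\le Cr^{-2}\sum_{y:v\in Q(y)}G_D(u,y)$. Now apply Lemma
\ref{lem:rw}(ii).
\end{proof}

\begin{lemma}\label{lem:dec}
If $d(v)>J^5$ and $0\le\lambda,\lambda'\le\theta/J$, then
\[ \Big|\Theta_v\big[e^{-\lambda L^{(1)}-\lambda'L^{(3)}}\big]
   -t(v)F_\lambda(v)F_{\lambda'}(v)\Big|\le Cm(v)\big(\eps(d(v))+J^{-c}\big). \]
\end{lemma}

\begin{proof}
Put $K=\lceil J\rceil$ and $\rho=\lfloor d(v)/K^2\rfloor$. Let $x_i\in D^c$ be the endpoint
of $\gamma_i$. Call a quantity negligible if it is $O(m(v)J^{-c})$.

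\emph{Step 1.} The following events have negligible $\Theta_v$-measure:
\begin{equation}\label{e:bad}
 \gamma_i\cap B(x_j,2K\rho)\neq\emptyset\quad(i\ne j),\qquad\qquad
 \cp(\gamma_i\setminus\sigma_\rho(\gamma_i))>\sqrt J.
\end{equation}
By symmetry we may take $i=3$. Under $\widetilde\Theta_v$, the walk is unconditioned once
it has left $B(v,d(v)/2)$, so Lemma \ref{lem:rw}(i) handles the first event. By Lemma
\ref{lem:end}(ii), off a negligible event
$\gamma_3\setminus\sigma_\rho(\gamma_3)\subset S[0,T_{\rho/K}]$. The capacity of this set
has $\widetilde\Theta_v$-integral at most $Cm(v)\log K$, by Lemma \ref{lem:rw}(iii).
Markov's inequality handles the second event.

\emph{Step 2.} Off the events \eqref{e:bad}, apply Lemma \ref{lem:split} with
$A_i=\sigma_\rho(\gamma_i)$ and $U_i=B(x_i,2\rho)$. Given the tripod, the $L^{(i)}$ exceed
independent copies of $N_\rho(\gamma_i)$ by amounts of mean $O(\sqrt J)$. Writing
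$h_\lambda(\gamma)=\E e^{-\lambda N_\rho(\gamma)}$, we obtain, up to a negligible error,
\[ \Theta_v\big[e^{-\lambda L^{(1)}-\lambda'L^{(3)}}\big]
   \approx\Theta_v\big[h_\lambda(\gamma_1)h_{\lambda'}(\gamma_3)\big]. \]
The same argument for a single branch shows that, whenever $d(v')=2\rho$,
\begin{equation}\label{e:single}
 \E h_\lambda(\Gamma_{v'})=\psi_\lambda(v')+O(J^{-c})
 =F_\lambda(v)+O\big(\eps(d(v))+J^{-c}\big).
\end{equation}
The last equality uses $\log(\rad(v)/\rad(v'))=O(\log J)$.

\emph{Step 3.} Let $T=T_{2\rho}$, and let $\Gamma'$ be the backward erasure of $S$ from
time $T$ on. On $E$ we have $h_\lambda(\gamma_3)=h_\lambda(\Gamma')$, by Lemma
\ref{lem:end}(i). Let $E'$ be the event that $S[0,T]$ and $B(S_T,K\rho)$ both avoid
$\gamma$.

Off a negligible event, $S$ stays in $B(S_T,K\rho)$ after time $T$. In that case $E'$
implies $E$, while $E\setminus E'$ implies the first event in \eqref{e:bad} with $j=3$. So
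$E\triangle E'$ is negligible. Since $E'$ is determined at time $T$, the strong Markov
property and \eqref{e:single} give
\[ \Theta_v[\chi\,h_\lambda(\gamma_3)]
   =F_\lambda(v)\,\Theta_v[\chi]+O\big(m(v)(\eps(d(v))+J^{-c})\big) \]
for every function $\chi(\gamma_1,\gamma_2)\in[0,1]$ and every $\lambda\le\theta/J$. Use
this first to remove $h_{\lambda'}(\gamma_3)$. Then, by the symmetry of the legs, use it
with $\chi=1$ to remove $h_\lambda(\gamma_1)$.
\end{proof}

\section{Dissipative waves}\label{sec:diss}

\subsection{The limit law of the number of contacts}\label{ssec:gamma}

Let $Y$ have density $ye^{-y}$ on $(0,\infty)$.

\begin{proposition}\label{prop:gamma}
As $d(v)\to\infty$, uniformly in $D$, the ratio $L_v/(a\log d(v))$ converges in law to $Y$.
\end{proposition}

\begin{proof}
Since $\E e^{-sY}=(1+s)^{-2}$, it suffices to show that $\eps(e^J)\to0$ as $J\to\infty$,
for each $\theta$. Let $\lambda\le\theta/J$ and $\omega=\psi_\lambda-F_\lambda$. If
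$d(v)\le J^5$, then $|\omega(v)|\le CJ^{-1}\log J$ by Lemma \ref{lem:rw}(iii).

The conformal radius satisfies $(\partial_x^2+\partial_y^2)\log\rad=-4\,\rad^{-2}$. By the
distortion theorem, the $k$-th derivatives of $\log\rad$ near $v$ are $O(d(v)^{-k})$. For
$d(v)>J^5$, Taylor expansion and Proposition \ref{prop:mass} therefore give
\begin{align*}
 \Delta F_\lambda(v)
 &=-\frac{8a\lambda\,\rad(v)^{-2}}{(1+a\lambda\log\rad(v))^{3}}+o\big(\lambda d(v)^{-2}\big)\\
 &=-\lambda\,t(v)\int_0^1F_\lambda(v)F_{s\lambda}(v)\,ds+o\big(\lambda d(v)^{-2}\big),
\end{align*}
uniformly as $J\to\infty$. Comparing with Lemmas \ref{lem:poisson} and \ref{lem:dec},
\begin{equation}\label{e:omega}
 |\Delta\omega(v)|\le CJ^{-1}\big[m(v)\big(\eps(d(v))+J^{-c}\big)+o(1)\,d(v)^{-2}\big].
\end{equation}
Since $t(v)\le Cd(v)^{-2}$, we also have $|\Delta\omega(v)|\le CJ^{-1}d(v)^{-2}$.

Now let $d(u)\le2^k$, where $k\le2J$. Stopping a walk from $u$ when $d\le J^5$ gives
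\[ |\omega(u)|\le CJ^{-1}\log J+\sum_{v:d(v)>J^5}G_D(u,v)\,|\Delta\omega(v)|. \]
The terms with $d(v)>d(u)/16$ contribute $O(1/J)$, by the second bound on $\Delta\omega$
and Lemma \ref{lem:rw}(ii). For the remaining terms use \eqref{e:omega}, together with
Lemmas \ref{lem:m} and \ref{lem:rw}(ii) at each dyadic scale. We get
\[ \eps(2^k)\le o(1)+\frac CJ\sum_{i<k}\eps(2^i),\qquad k\le2J. \]
Gr\"onwall's inequality yields $\eps(2^k)\le e^{2C}o(1)$.
\end{proof}

\subsection{The lower tail}

To use \eqref{e:join} with $x=0$, we need uniform integrability of $(\log d(v))/L_v$.

\begin{proposition}\label{prop:tail}
For integers $\rho\ge2$, for $d(v)\ge2\rho$ and $m\ge1$,
\[ \Pr[L_v\le m]\le\Pr[N_\rho(\Gamma_v)\le m]\le C(m/\log\rho)^{3/2}. \]
\end{proposition}

\begin{proof}
Fix $m$, and let $q(\rho)$ be the supremum of $\Pr[N_\rho(\Gamma_v)\le m]$ over $D$ and
$v$. By Lemma \ref{lem:end}(i), it suffices to take $d(v)=2\rho$ in this supremum. We show
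that there are absolute constants $M$ and $\rho_0$ such that
\begin{equation}\label{e:rec}
 q(\rho^M)\le M^{-3/2}q(\rho)+Ce^{-c\sqrt{\log\rho}}
 \qquad\text{for }\rho\ge\rho_1:=\lceil\max\{\rho_0,e^m\}\rceil.
\end{equation}
Iterating gives $q(\rho_1^{M^i})\le CM^{-3i/2}$. Since $q$ is non-increasing, this proves
the proposition.

Put $R=\rho^M$ and $K=\lceil e^{\sqrt{\log\rho}}\rceil$. Let $d(v)=2R$, and let
$\Gamma=\Gamma_v$ end at $x$. Let $y$ be the first vertex of $\Gamma$ with $d(y)=K\rho$,
and let $\Gamma^+$ be the part of $\Gamma$ up to $y$. Let $\sigma'$ be the longest final
segment of $\Gamma^+$ inside $B(y,R/2)$, and define
\[ A^+=\sigma'\setminus B(y,4K^2\rho),\qquad U^+=B(y,R)\setminus B(y,2K^2\rho),\qquad
   N^+=N(A^+,U^+). \]
Except with probability $CK^{-c}$, the part of $\Gamma$ after $y$ stays in $B(y,K^2\rho)$.
In that case Lemma \ref{lem:split} shows that, given $\Gamma$, the variable $N_R(\Gamma)$
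dominates the independent sum $N^++N_\rho(\Gamma)$.

The conditional law of $N^+$ depends only on $\Gamma^+$. By \eqref{e:branch}, given
$\Gamma^+$ the rest of $\Gamma$ is the erasure of a walk from a uniform neighbour of $y$,
conditioned to avoid $\Gamma^+$. From any point with $d=2\rho$, the avoidance probability
is at least $1-CK^{-c}\ge1/2$. By Lemma \ref{lem:end}(i), it follows that
$\Pr[N_\rho(\Gamma)\le m\,|\,\Gamma^+]\le2q(\rho)$. Since $m\le\log\rho$, we obtain
\begin{equation}\label{e:rec2}
 \Pr[N_R(\Gamma)\le m]\le2q(\rho)\,\Pr[N^+\le\log\rho]+CK^{-c}.
\end{equation}

It remains to estimate $N^+$. Off an event of probability $CK^{-c}$, Lemma
\ref{lem:end}(ii) gives
\begin{align*}
 \Gamma\setminus\big(A^+\cup\sigma_\rho(\Gamma)\big)
 &\subset\big(\Gamma\setminus\sigma_{R/4}(\Gamma)\big)
  \cup\big((\Gamma\setminus\sigma_\rho(\Gamma))\cap B(x,5K^2\rho)\big)\\
 &\subset S[0,T_{R/K}]\cup S[T_{5K^2\rho},T_{\rho/K}].
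\end{align*}
The last set has mean capacity $O(\log K)$. So Lemma \ref{lem:split} provides a coupling in
which $(L_v-N^+-N_\rho(\Gamma))/\log\rho\to0$ in probability as $\rho\to\infty$, uniformly
in $D$. Moreover, $N_\rho(\Gamma)$ is dominated by a mixture of variables $L_{v'}$ with
$d(v')=2\rho$. By Proposition \ref{prop:gamma},
\[ \limsup_{\rho\to\infty}\,\sup_{D,v}\Pr[N^+\le\log\rho]
   \le\Pr[aMY\le M^{1/8}+2]+\Pr[aY\ge M^{1/8}]\le CM^{-7/4}. \]
Choose an integer $M$ for which the right hand side is less than $M^{-3/2}/2$. Then
\eqref{e:rec2} gives \eqref{e:rec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diss}.]
Put $X=L_o/(a\log d)$. By \eqref{e:waves} and \eqref{e:join}, the expectation in the
theorem equals $\E[X^{-1}\mathbf 1_{X>t}]/(a\log d)$. By Proposition \ref{prop:gamma}, $X$
converges in law to $Y$. By Proposition \ref{prop:tail}, $X^{-1}$ is uniformly integrable.
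Finally, $\E[Y^{-1}\mathbf 1_{Y>t}]=e^{-t}$.
\end{proof}

\section{Consecutive waves}\label{sec:contr}

In this section the sandpile lives on $\Lambda=\Lambda_n$, and we call $\Lambda^c$ the
sink. For $z\ne o$, define
\[ \tilde\kappa=\tau(\Lambda)^{-1}\,
   \#\{\zeta\in\cR':\text{$z$ burns neither from $o$ nor from the sink}\}. \]

\begin{lemma}\label{lem:avoid}
In the uniform forest on $\Lambda$, we have
$\Pr[\Gamma_z\cap B(o,r)\ne\emptyset]\le C(r/|z|)^c$ for $r\ge1$.
\end{lemma}

\begin{proof}
We use chronological erasure. Condition on the walk up to its last visit to $B(o,r)$. Let
$\gamma$ be the part of its current loop-erasure before the first entrance to $B(o,r)$. If
the rest of the walk hits $\gamma$, then $\Gamma_z$ avoids $B(o,r)$. The rest of the walk
is conditioned not to return to $B(o,r)$. By the Harnack inequality, it still makes a
circuit with conditional probability at least $c$ in each dyadic annulus between radii
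$2r$ and $|z|/2$. Each such circuit hits $\gamma$.
\end{proof}

\begin{lemma}\label{lem:both}
We have $\tilde\kappa\le\kappa_n(z)\le\tilde\kappa+C|z|^{-c}$. Moreover,
\[ \tilde\kappa=\tau(\Lambda)^{-1}\,
   \#\{\zeta\in\cR':\text{$z$ burns from $o$, and also burns from the sink}\}. \]
\end{lemma}

\begin{proof}
Let $\zeta$ be obtained from $\xi\in\cR'$ by toppling the wave $W(\xi)$. The map
$\xi\mapsto\zeta$ is a product of addition operators, so it permutes $\cR'$. Burning from
$o$ and the sink together topples every vertex exactly once. Hence the set that burns from
the sink in $\zeta$ is $\Lambda\setminus W(\xi)$. This shows that as many configurations
fail to burn $z$ from the sink as burn $z$ from $o$, which gives the displayed formula.

It also shows that $\tilde\kappa$ counts the $\xi$ with $z\in W(\xi)\setminus W(\zeta)$.
Now $W(\zeta)$ is the next wave, unless $W(\xi)$ is a last wave, in which case $W(\xi)$
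misses a neighbour of $o$. Attaching $o$ to such a neighbour, we see from \eqref{e:waves}
that $z$ lies in the last wave with probability at most $\Pr[o\in\Gamma_z]\le C|z|^{-c}$.
\end{proof}

\subsection{The upper bound}

Apply Lemma \ref{lem:burn} on $\Lambda\setminus\{o\}$ with the following rule. First
complete the burning from $o$, which gives $W$. Then burn from the sink, using for as long
as possible only edges from the sink and from vertices with no neighbour in $W$. Each
vertex whose edges are used in this phase burns from the sink alone. If $z\notin W$ and
no vertex of $\Gamma_z$ has a neighbour in $W$, induction along the branch shows that $z$
is such a vertex.

Therefore $\tilde\kappa$ is at most the $\mu_{\Lambda,o}$-measure of the event that
$z\notin W$ and $\Gamma_z$ is adjacent to $W$. Let $D_\gamma$ be the component of $o$ in
$\Lambda\setminus\gamma$. Decomposing according to $\Gamma_z$ and using \eqref{e:branch},
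\[ \tilde\kappa\le\sum_{\gamma\not\ni o}\Pr[\Gamma_z=\gamma]\ \mu_{D_\gamma,o}[L(W)>0], \]
where $\Pr$ refers to the uniform forest on $\Lambda$, and $L$ refers to $D_\gamma$.

Each $D_\gamma$ satisfies Assumption \ref{a:D}. By Theorem \ref{thm:diss} and
\eqref{e:waves}, the last factor is at most $(\pi/3+o(1))/((1-\delta)\log|z|)$ when
$\gamma$ avoids $B(o,|z|^{1-\delta})$. By \eqref{e:join} it is always at most $1$, and by
Lemma \ref{lem:avoid} the remaining $\gamma$ have probability $O(|z|^{-c\delta})$. As
$\delta>0$ is arbitrary, Lemma \ref{lem:both} gives the upper bound in Theorem
\ref{thm:contr}(i).

\subsection{Branches without contacts}

\begin{lemma}\label{lem:box}
Let $r$ be a large integer, and suppose that every component of $Z\subset B(u,2r)$ has
diameter at least $r$. In the uniform forest on $B(u,3r)\setminus Z$, the probability that
some neighbour of $Z$ is joined to $B(u,3r)^c$ is at most $C/\log r$.
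\end{lemma}

\begin{proof}
Let $L$ count the edges from $Z$ to such neighbours. The probability equals
$\sum_e\E[L^{-1};\,e\text{ is counted}]$. Put $\rho=\lfloor\sqrt r\rfloor$. Given the
branch at $e$, read as a path $\gamma$ ending in $Z$, the variable $L$ dominates
$N_\rho(\gamma)$, defined with $Z$ in place of $D^c$.

Reverse the walks that generate these branches. We get walks from $B(u,3r)^c$ to $Z$, and
$\gamma$ is the backward erasure. Stop them at the first point $v'$ at distance $2\rho$
from $Z$. The stopped walks have total weight at most
$\cC(B(u,2r+2\rho),B(u,3r)^c)\le C$. By the proof of Lemma \ref{lem:end}(i), the walk from
$v'$ determines $\sigma_\rho(\gamma)$.

The component $D$ of $v'$ in $B(v',r/4)\setminus Z$ satisfies Assumption \ref{a:D}, with
$d(v')=2\rho$. Except with probability $Cr^{-c}$, the walk from $v'$ hits $Z$ before
leaving $B(v',r/8)$, and then $N_\rho$ is the same as in $D$. Proposition \ref{prop:tail}
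gives $\E[1/N_\rho(\Gamma_{v'})]\le C/\log r$, and the lemma follows.
\end{proof}

Let $n\ge2|z|$, with $|z|$ large, and take the uniform forest on $\Lambda$. Suppose that
$\Gamma_o$ and $\Gamma_z$ first meet at $x\in\Lambda$, and let $\gamma_o,\gamma_z$ be their
parts before $x$. For a constant $r_0$, put $B=B(x,r_0)\cap\Lambda$. Let
$\gamma_o',\gamma_z'$ be the parts before the first entrance to $B$. Call the forest
\textbf{clean} if $x$ exists, $o,z\notin B$, and:
\begin{itemize}
\item the branch of every neighbour of $\gamma_z'$ first meets
$\Gamma_o\cup\Gamma_z\cup\Lambda^c$ in $\gamma_z$;
\item the branch of every neighbour of $\gamma_o'$ first meets this set in
$\gamma_o\cup\gamma_z$.
\end{itemize}
In particular, none of these neighbours lies in $\Lambda^c$.

\begin{lemma}\label{lem:clean}
For a suitable $r_0$, the forest is clean with probability at least $(\log|z|)^{-C}$.
\end{lemma}

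\begin{proof}
Given $\Gamma_o$, the path $\gamma_z$ is the erasure of a walk in the component of $z$ in
$\Lambda\setminus\Gamma_o$. This component satisfies Assumption \ref{a:D}. The walk hits
$\Gamma_o$ before the sink with probability at least some $c_0>0$, since it may make a
circuit around $o$. By Lemma \ref{lem:rw}, for large $r_0$ and $C$, each of the following
fails with probability at most $c_0/10$:
\begin{itemize}
\item[(a)] $o\notin B$, and $\gamma_z'$ has no neighbour in $\Gamma_o\cup\Lambda^c$;
\item[(b)] $\gamma_z$ is covered by boxes $Q(u_i)$ of this component with
$\sum_i1/\log(2d(u_i))\le C\log\log|z|$.
\end{itemize}
The same is true with $o$ and $z$ exchanged. So with probability at least $c_0/2$, the
point $x$ exists and all four statements hold. Condition on such $\Gamma_o$ and $\Gamma_z$.

Colour $\gamma_z$ red and $\Gamma_o\cup\Lambda^c$ blue. Go through the boxes $Q(u_i)$ in
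turn, sampling the branches of the neighbours of $\gamma_z'\cap Q(u_i)$. Call a box
successful if all these branches are joined to red. Earlier successes only add red roots,
so by (M) they can only help.

If $r=\lfloor d(u_i)/10\rfloor$ is large, let $Z$ be the union of the components of
$\gamma_z\cap B(u_i,2r)$ that meet $Q(u_i)$. Each has diameter at least $r$, because
$\gamma_z$ ends next to $x$. The box $B(u_i,3r)$ contains no blue root. So (M) and Lemma
\ref{lem:box} give success with probability at least $1-C/\log r$. If $r$ is bounded,
success has probability at least $c$, since by (a) each of the boundedly many walks can
step directly onto $\gamma_z'$. By (b), all boxes are successful with probability at least
$(\log|z|)^{-C}$.

Now recolour $\gamma_o$ red, and repeat the argument for $\gamma_o'$. The remaining blue
roots lie in $\Gamma_z\cup\Lambda^c$, so the same bound holds.
\end{proof}

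\subsection{The lower bound}

We turn clean forests into configurations in which $z$ burns both from $o$ and from the
sink.

\emph{Step 1.} In a clean forest, delete the outgoing edges of the vertices of $B$ and of
the last vertex of $\gamma_o'$, and reverse $\gamma_o'$. This gives a forest $F$ on
$\Lambda\setminus(B\cup\{o\})$. Let $V_s,V_o,V_B$ be the sets joined to the sink, to $o$
and to $B$, with the roots included. Cleanness implies:
\begin{itemize}
\item[(1)] $B$ has a neighbour in $V_s$;
\item[(2)] $B$ has a neighbour in $V_o$ whose branch has no neighbour in $V_s$;
\item[(3)] $z\in V_B$, and the branch of $z$ has no neighbour in $V_s\cup V_o$.
\end{itemize}
Only edges meeting $B$ were deleted, so each pair $(x,F)$ comes from boundedly many clean
forests.

\emph{Step 2.} Apply Lemma \ref{lem:burn} on $\Lambda\setminus(B\cup\{o\})$ in three
stages. Burn as much as possible from the sink, then continue from $o$, and then from $B$.
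The stages burn $V_s$, $V_o$ and $V_B$ respectively. In each of the last two stages, begin
by using only edges from the new roots and from vertices that received no particle in an
earlier stage. Let $O\subset V_o$ and $P\subset V_B$ be the sets of vertices whose edges
are used in these initial phases. Then $O$ burns from $o$ alone, and $P$ burns from $B$
alone, in each case without help from vertices outside the set.

Let $\zeta$ be the sandpile corresponding to $F$, extended by $\zeta=3$ on $B$. By (2) and
(3), and induction along the branches, $O$ contains a neighbour of $B$ and $P$ contains
$z$. Since $B$ is connected, all of it burns once it receives a particle. Hence
$\zeta\in\cR'$. Moreover, $z$ burns from the sink through $V_s$, $B$ and $P$, and it burns
from $o$ through $O$, $B$ and $P$. On the other hand, when $B$ is held, burning from $o$
and the sink together reaches only $V_s\cup V_o$ outside $B$, and so does not reach $z$.

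\emph{Step 3.} Given $x$, the map $F\mapsto\zeta$ is injective. We claim that one $\zeta$
cannot arise from two disjoint boxes $B$ and $B'$. Suppose it does, and mark the sets
belonging to $B'$ with a prime.

As $\zeta=3$ on $B'$, this box is either contained in $V_s$ or disjoint from it. So at
least one of the disjoint sets $V_s$ and $O$ avoids $B'$. Consequently $B$ burns when $B'$
is held, and therefore $B\cap P'=\emptyset$. By symmetry, $B'$ burns when $B$ is held. But
then $P'$, which contains $z$, also burns when $B$ is held. This contradicts Step 2.

\begin{proof}[Proof of Theorem \ref{thm:contr}.]
By Steps 1 and 3, each $\zeta$ comes from boundedly many clean forests. By Step 2 and Lemmas
\ref{lem:both} and \ref{lem:clean},
\[ \kappa_n(z)\ge\tilde\kappa\ge c\,\Pr[\text{the forest is clean}]\ge(\log|z|)^{-C}. \]
Together with the upper bound already proved, this gives (i). Part (ii) follows by summing
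over $z$, since $\E\sum_k|W_k\setminus W_{k+1}|=\sum_z\kappa_n(z)$. For bounded $|z|$ we
use that $\kappa_n(z)$ is at most the expected number of waves, which is $O(\log n)$.
\end{proof}

\end{document}
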